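\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\del}{\partial}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Int}{int}

\title{Topology of complete manifolds of uniformly positive weighted Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove, in every dimension $n\ge3$, the conjecture that a complete weighted Riemannian manifold with $\Ric_\infty\ge K>0$ has finite topological type. For $n\ge6$ we construct such a structure on every simply connected open manifold with finitely many ends, each simply connected at infinity. In the opposite direction, we show that the curvature bound forces the complement of every compact domain to have finitely presented fundamental groups. We also classify the orientable open $3$-manifolds which occur.
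\end{abstract}

\section{Introduction}

This paper concerns the topology of a complete Riemannian manifold $(M,g)$ carrying a weight function $\psi$ such that
\begin{equation}\label{eq:main}
\Ric_\infty:=\Ric+\Hess\psi\ge g.
\end{equation}
Any positive constant lower bound can be brought to this form by scaling, and equality defines the gradient shrinking Ricci solitons. The Gaussian weight on $\R^n$ shows that the Bonnet--Myers theorem fails under \eqref{eq:main}, so one asks which consequences of compactness survive.

The weighted volume and the fundamental group are finite \cite{WW,Wy}. Fang--Man--Zhang \cite{FMZ} proved that $M$ has \emph{finite topological type}, namely it is homeomorphic to the interior of a compact manifold with boundary, under either of two additional hypotheses: that $\Ric$ is bounded above, or that $\Ric$ is bounded below and the injectivity radius is positive. The \emph{finite type conjecture}, which goes back to their paper, asserts that \eqref{eq:main} alone suffices. It holds for surfaces, by the finiteness of the fundamental group. To our knowledge it has been open in all higher dimensions.

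We show that \emph{the conjecture fails in every dimension $n\ge3$} (Theorem~\ref{th:counter}). In dimensions $n\ge6$, the bound \eqref{eq:main} can be achieved on every simply connected open manifold exhausted by compact domains with simply connected boundary components (Theorem~\ref{th:exist}). In particular, every simply connected, countable, finite-dimensional homotopy type occurs (Corollary~\ref{cr:homotopy}).

The conjecture is nevertheless correct at the level of fundamental groups. We prove that \emph{under \eqref{eq:main} every component of the complement of a compact domain has finitely presented fundamental group} (Theorem~\ref{th:fp}), and that all large balls have the same fundamental group as $M$ (Theorem~\ref{th:ball}). These results apply to all complete gradient shrinking solitons, and they rule out some simply connected manifolds, such as the Whitehead manifold and its products with spheres. In dimension three the obstruction and the construction meet, and we obtain a classification (Theorem~\ref{th:3d}).

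Our setting is related to the work of Lu--Minguzzi--Ohta \cite{LMO} on singularity theorems. They wrote the weighted Raychaudhuri equation in a family of time parameters indexed by $\epsilon$, and identified the \emph{$\epsilon$-range} in which a negative weighted expansion forces geodesics to focus. For $\Ric_\infty$ this range is $|\epsilon|<1$, whereas \eqref{eq:main} corresponds to the excluded endpoint $\epsilon=1$. We use the classical equation at this endpoint both to restrict the topology and to build examples.

The constructions closest to ours are those of Reiser--Tripaldi \cite{RT}. They preserved $\Ric_\infty>0$ on closed manifolds under certain connected sums, and under surgeries on round, totally geodesic spheres. We use their gluing theorem, together with the core metrics originating in \cite{Pe,Bu}. The idea of letting a weight, or an extra warped factor, pay for a change of cone angle appears in \cite{HNW,RT}; see also \cite{Zh}. Recently Li \cite{Li} obtained $\Ric_\infty>0$ on homotopy spheres. Examples of infinite type with $\Ric>0$, necessarily without a uniform bound, go back to Sha--Yang \cite{SY}. The proof of Theorem~\ref{th:fp} adapts a two-point estimate of Bamler \cite{Ba} for Ricci flows, and the quasi-retraction argument of Alonso \cite{Al}.

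\subsection{The structure of the argument}

Three observations underlie the proofs.
\begin{enumerate}[I.]
\item Under \eqref{eq:main} the weighted expansion of a geodesic congruence decreases at least linearly. Hence long geodesic loops are unstable, and the diffusion associated with $\psi$ drifts toward a compact set. This gives the finiteness theorems.

\item At $\epsilon=1$ a very negative weighted expansion does not force focusing. In fact, the Raychaudhuri equation can be integrated along a narrowing neck so that the weighted expansion ends up \emph{small relative to the width of the neck}. Compact pieces with $\Ric_\infty>0$ can therefore be joined one after another, each at a scale so small that \eqref{eq:main} holds.

\item Outside a convex boundary, a steep weight compensates for the curvature of any expanding family of metrics. Combined with the necks, this allows us to attach handles.
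\end{enumerate}

\subsection{Notations and organization of the paper}

Manifolds, metrics and weights are smooth. The manifold $M$ is connected, without boundary, and of dimension $n\ge2$. A \emph{domain} is a smooth codimension zero submanifold with boundary, and $D^k$ is the closed unit disc. We write $\Ric_\infty(v):=\Ric_\infty(v,v)$, and call a weighted manifold \emph{positive} if $\Ric_\infty>0$. The tensor $\Ric_\infty$ is unchanged when $g$ is multiplied by a constant or a constant is added to $\psi$. Thus a compact positive manifold satisfies any prescribed constant lower bound after shrinking.

Section~\ref{sc:Ray} collects the consequences of the weighted Raychaudhuri equation. Necks and handles are constructed in Sections~\ref{sc:neck} and \ref{sc:handle}. Section~\ref{sc:pi}, which depends only on Section~\ref{sc:Ray}, contains the finiteness theorems. The existence and classification theorems are deduced in Section~\ref{sc:top}.

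\section{Weighted Raychaudhuri equation}\label{sc:Ray}

\subsection{The endpoint of the $\epsilon$-range}

Let $\eta$ be a unit speed geodesic in a congruence issuing from a point, or orthogonally from a hypersurface. Let $\mathsf B$ be the shape operator of the congruence, with trace $\theta$ and traceless part $\sigma$, and write $\psi$ also for $\psi\circ\eta$. Put $m:=n-1$. Following \cite[Section~5]{LMO}, denote by $*$ the derivative $\e^{2(1-\epsilon)\psi/m}\,d/dt$, and set
\[
\theta_\epsilon:=\e^{2(1-\epsilon)\psi/m}(\theta-\psi'),\qquad
\sigma_\epsilon:=\e^{2(1-\epsilon)\psi/m}\sigma.
\]
The weighted Raychaudhuri equation, whose derivation does not depend on the signature, reads
\[
\theta_\epsilon^*+\frac{1-\epsilon^2}{m}\theta_\epsilon^2
+\frac1m(\epsilon\theta_\epsilon+\psi^*)^2+\trace(\sigma_\epsilon^2)+\Ric_\infty(\eta^*)=0.
\]
For $|\epsilon|<1$ the second term drives a negative $\theta_\epsilon$ to $-\infty$. For $\epsilon=1$ this term disappears, and we are left with the classical identity (see \cite{WW})
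\begin{equation}\label{eq:Ray}
\theta_1'+\trace(\mathsf B^2)+\Ric_\infty(\dot\eta)=0.
\end{equation}
In particular, \eqref{eq:main} gives $\theta_1'\le-1$. This is still enough to produce conjugate points on a geodesic which returns to its starting point.

\begin{lemma}[Long loops are unstable]\label{lm:loop}
Let $(M,g,\psi)$ be complete and satisfy \eqref{eq:main}, and let $p\in M$. There is $l_0>0$ such that every geodesic from $p$ to $p$ of length $l>l_0$ has positive index.
\end{lemma}

\begin{proof}
Fix $\delta>0$ smaller than the injectivity radius at $p$. Choose $c>0$ such that the congruence from $p$ has $\theta_1(\delta)\le c$ in all directions. Let $\eta$ be a geodesic from $p$ to $p$ of length $l>2\delta$ with nonnegative index form $I$. Then no interior point is conjugate to either endpoint. The congruences issuing from the two endpoints thus have expansions $\theta,\bar\theta$ at the midpoint.

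Take an orthonormal basis $(e_i)$ of $\dot\eta(l/2)^\perp$. Let $V_i$ be the broken Jacobi field which equals $e_i$ at the midpoint and vanishes at the endpoints. The two congruences run in opposite directions, so the derivatives of $\psi$ cancel, and \eqref{eq:Ray} yields
\[
0\le\sum_i I(V_i,V_i)=\theta+\bar\theta=\theta_1+\bar\theta_1\le2c-(l-2\delta).
\]
Hence we can take $l_0:=2c+2\delta$.
\end{proof}

\subsection{Laplacian comparison}

Put $L:=\Delta-\langle\nabla\psi,\nabla\,\cdot\,\rangle$. The second inequality below is the weighted form of Bamler's estimate \cite{Ba}. Its constant does not depend on $\psi$.

\begin{lemma}[One- and two-point comparison]\label{lm:Lap}
Let $E$ be a weighted manifold with nonempty boundary, complete for its length distance $d$ and satisfying \eqref{eq:main}. Suppose that the inward normal congruence has $\theta_1\le c_0$ on $\del E$. Put $r:=d(\cdot,\del E)$ and $H:=4+(n-1)\pi^2/2$. Then, in the barrier sense,
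\begin{align}
Lr&\le c_0-r &&\text{on }\{r>0\},\label{eq:Lr}\\
(L_x+L_y)\,d^2&\le H-2d^2 &&\text{on }\{(x,y)\,|\,d(x,y)<r(x)\}.\label{eq:Ld}
\end{align}
\end{lemma}

\begin{proof}
Where $r$ is smooth, \eqref{eq:Lr} follows by integrating \eqref{eq:Ray} along a shortest geodesic from $\del E$. At an arbitrary point, varying such a geodesic by parallel normal fields gives an upper barrier obeying the same bound.

Let $0<l:=d(x,y)<r(x)$. A minimal geodesic $\eta:[0,l]\to E$ from $x$ to $y$ avoids $\del E$. Take a parallel orthonormal frame $(e_i)$ of $\dot\eta^\perp$. Use the variation fields $\cos(\pi t/2l)e_i$ to move $x$, and $\sin(\pi t/2l)e_i$ to move $y$. Since $\cos^2+\sin^2=1$, the second variation formula gives
\[
(\Delta_x+\Delta_y)d\le\frac{(n-1)\pi^2}{4l}-\int_0^l\Ric(\dot\eta)\,dt
\]
in the barrier sense. The first order terms contribute $\psi'(0)-\psi'(l)=-\int_0^l\psi''\,dt$. Hence $(L_x+L_y)d\le(n-1)\pi^2/(4l)-l$, and \eqref{eq:Ld} follows. On the diagonal $d^2$ is smooth and $(L_x+L_y)d^2=4n\le H$.
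\end{proof}

\subsection{Warped products}

Let $(\Sigma,g_\Sigma,\psi_\Sigma)$ be a weighted manifold of dimension $m$. On the product of an interval with $\Sigma$, consider
\[
g=dt^2+h(t)^2g_\Sigma,\qquad\psi=\psi_\Sigma+\varphi(t),
\]
and put
\[
b:=h'/h,\qquad\mu:=\varphi'-mb.
\]
Thus $-\mu$ is the weighted expansion $\theta_1$ of the $t$-lines. For $v=v_0\del_t+X$ with $X$ tangent to $\Sigma$, the usual warped product formulas give
\begin{equation}\label{eq:warp}
\Ric_\infty(v)=(\mu'-mb^2)v_0^2-2bv_0\,d\psi_\Sigma(X)+\Ric^\Sigma_\infty(X)+(\mu b-b')|X|^2,
\end{equation}
where $|X|$ is measured by $g$. The coefficient of $v_0^2$ is \eqref{eq:Ray}. We will regard $h$ and $\mu$ as the free data, and recover $\varphi$ by integration.

\section{Necks and blocks}\label{sc:neck}

\begin{definition}[Inlets, outlets, blocks]\label{df:block}
A compact boundary component $\Sigma$ of a weighted manifold is \emph{cylindrical}, with \emph{cross-section} $(g_\Sigma,\psi_\Sigma)$, if it has a collar on which $g=dt^2+g_\Sigma$ and $\psi=\psi_\Sigma+\varphi(t)$. Any such component may be used as an \emph{outlet}. It may be used as an \emph{inlet} if the inward derivative of $\psi$ is positive.

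Cross-sections are compared up to scaling the metric and adding a constant to the weight. A cross-section is \emph{round} if it is a round sphere with constant weight. A \emph{block} is a compact positive manifold all of whose boundary components are cylindrical.
\end{definition}

\subsection{Joining an outlet to an inlet}

No bound on the derivative of $\psi$ at the outlet is needed in the next lemma.

\begin{lemma}[Necks]\label{lm:neck}
Let $W_0$ satisfy $\Ric_\infty>g$, and $\Ric_\infty>10g$ near an outlet $\Sigma$. Let $W_1$ be a compact positive manifold having an inlet with the same cross-section. After shrinking $W_1$ and adding a constant to its weight, we can join $W_0$ to $W_1$ by a cylinder over $\Sigma$ of length at least $1$, so that $\Ric_\infty>g$ on the union and $\Ric_\infty>10g$ on $W_1$.
\end{lemma}

\begin{proof}
Scale $W_1$ so that both cross-sections equal $(g_\Sigma,\psi_\Sigma)$; note that $\Ric^\Sigma_\infty>10g_\Sigma$. Let $\mu_1>0$ be the inward derivative of the weight at the inlet. Let $\mu_0>0$ exceed the outward derivative of the weight at the outlet. Put $\Lambda:=m+\max|d\psi_\Sigma|^2_{g_\Sigma}$, where $m=\dim\Sigma$, and fix $\delta\in(0,1/10)$ with
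\[
\delta\mu_0+\Lambda\delta^2\le1,\qquad\Lambda\delta<\mu_1.
\]
Given $a\in(0,1/2)$, choose $h:[0,l]\to[a,1]$, equal to $1$ near $0$ and to $a$ near $l$, such that
\[
1\le l\le2/\delta,\qquad-\delta\le h'\le0,\qquad hh''\le1.
\]
To obtain it, round off the two corners of a piecewise linear function. The lower corner is rounded over an interval of length $a$, on which $h\le2a$ and $h''\le2\delta/a$.

Define
\[
\mu(t):=\mu_0+2t+\Lambda\int_0^tb^2.
\]
Since $\int_0^tb^2\le\delta\int_0^t|h'|h^{-2}\le\delta/h(t)$, we have
\begin{equation}\label{eq:hmu}
0<h\mu\le h\,(\mu_0+4/\delta)+\Lambda\delta.
\end{equation}
Consequently $h^2(\mu b-b')=h\mu h'-hh''+(h')^2\ge-6$. The mixed term in \eqref{eq:warp} has absolute value at most $(\Lambda-m)b^2v_0^2+h^{-2}|X|^2$. Therefore
\[
\Ric_\infty(v)\ge2v_0^2+(10-6-1)h^{-2}|X|^2\ge2|v|^2
\]
on $[0,l]\times\Sigma$.

Multiply the metric of $W_1$ by $a^2$, so that the derivative of the weight at its inlet becomes $\mu_1/a$. For small $a$ we have $\Ric_\infty>10g$ on $W_1$ and, by \eqref{eq:hmu}, $\mu(l)<\mu_1/a$. At both junctions the metric is now a product, $\varphi''>1$ on either side, and $\varphi'$ jumps upward. Insert at each junction a short product cylinder, on which $\varphi'$ interpolates smoothly with $\varphi''>1$. Adjusting the additive constants completes the proof.
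\end{proof}

By scaling down and back, the lemma also joins any two compact positive manifolds along a matching outlet and inlet. The result is positive, and the first manifold is unchanged.

\begin{proposition}[Assembling blocks]\label{pr:tree}
Let $M$ be cut into compact pieces along a locally finite family of disjoint closed two-sided hypersurfaces, with dual graph a rooted tree. Suppose that each piece is a block, and that the two cross-sections on each hypersurface agree. Suppose also that, in each piece other than the root, the boundary component facing the root is an inlet. Then $M$ carries a complete metric and a weight with $\Ric_\infty>g$.
\end{proposition}

\begin{proof}
Shrink the root until $\Ric_\infty>10g$, and attach the other blocks generation by generation using Lemma~\ref{lm:neck}. No step alters what was built earlier, and inserting cylinders does not change the diffeomorphism type. The tree is locally finite, so a divergent curve crosses infinitely many necks. Each has length at least $1$, which proves completeness.
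\end{proof}

\subsection{Blocks with round cross-sections}

\begin{lemma}[Spherical blocks]\label{lm:round}
Let $k\ge3$ and $j\ge0$.
\begin{enumerate}[{\rm(i)}]
\item A spherical space form of dimension $k$ with $j$ open balls removed is a block with round outlets.
\item The sphere $\Sph^k$ with $j+1$ open balls removed is a block with one round inlet and $j$ round outlets.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{eq:warp} take the unit sphere $\Sigma=\Sph^m$, with $m=k-1\ge2$ and $\psi_\Sigma=0$. Introduce the time $\tau$ by $dt=h\,d\tau$, and denote its derivative by a dot. Put $s:=-h'$ and $w:=h\mu$. Any two functions $s(\tau),w(\tau)$ determine a warped product, through $\dot h=-sh$ and $\dot\varphi=w-ms$. The radial and spherical eigenvalues of $h^2\Ric_\infty$ are
\[
\dot w+s(w-ms),\qquad\dot s+m-1-ws+s^2.
\]
The choice $s=\tanh\tau$, $w=m\tanh\tau$ for $\tau>0$ describes a round hemisphere with constant weight, its pole being at $\tau=\infty$.

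Keep $w=m\tanh\tau$, and allow any $s$ with
\begin{equation}\label{eq:s}
0\le s\le\tanh\tau,\qquad\dot s>-(1-s)^2.
\end{equation}
The radial eigenvalue is then positive. So is the spherical one, because
\[
m-1-ws+s^2\ge(1-s)(m-1-s)\ge(1-s)^2.
\]
On an interval where $s=0$ the metric is a round cylinder.

Given $\tau_1>0$, fix $s_1\in(\tanh\tau_1,1)$. Let $s=\tanh\tau$ up to $\tau_1$. Continue it with $0\le s\le\min\{s_1,\tanh\tau\}$ and $\dot s>-(1-s_1)^2$, until it becomes identically zero. Then \eqref{eq:s} holds. This replaces an arbitrarily small ball, in a region of constant positive curvature and constant weight, by a collar with a round outlet. Assertion (i) follows.

Next let $s$ be nondecreasing on $[1,\infty)$, with $s\le\tanh\tau$, vanishing near $1$ and equal to $\tanh\tau$ for $\tau\ge2$. We get a positive disc whose boundary is a round inlet, since $\dot\varphi(1)>0$. Near the pole it is round with constant weight, and we create the $j$ outlets there.
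\end{proof}

A \emph{core metric} on a closed manifold is a metric with $\Ric>0$ containing an isometric copy of a round hemisphere of the same dimension. Such metrics exist on $\mathbb{CP}^2$ and on $\Sph^p\times\Sph^q$ for $p,q\ge2$; see \cite[Section~1]{RT} and the references there.

We also need the gluing theorem \cite[Theorem~A]{RT}. Suppose that two positive manifolds are identified by a weight-preserving isometry of compact boundary components. Suppose that the sum of the two second fundamental forms, and the sum of the two weighted mean curvatures, are nonnegative for the outward normals. Then the union has a smooth positive structure, unchanged outside an arbitrarily small neighborhood of the junction.

\begin{lemma}[Blocks from cores]\label{lm:core}
If $N$ has a core metric and dimension $k\ge3$, then $N$ with two open balls removed is a block with one round inlet and one round outlet.
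\end{lemma}

\begin{proof}
The complement $Y$ of the open hemisphere has round, totally geodesic boundary. Give it a $C^2$-small weight which vanishes on $\del Y$ and has constant inward derivative $\delta>0$ there. Glue to $Y$, along $t=0$, the product $[-\delta/2,0]\times\del Y$ with weight $\delta t+t^2/2$. Both sums in the gluing theorem vanish, so $Y$ becomes a block with a round inlet. Now join it to one outlet of the block of Lemma~\ref{lm:round}(ii) with $j=2$.
\end{proof}

\section{Handles}\label{sc:handle}

In this section all manifolds are compact, and only positivity has to be preserved. A boundary component is \emph{convex} if its second fundamental form for the outward normal $\nu$ is positive definite, and \emph{weakly convex} if it is nonnegative. A weakly convex component of a positive manifold can be made convex: replace $g$ by $\e^{2\kappa u}g$, where $u$ is supported near the component, $\del_\nu u>0$, and $\kappa>0$ is small.

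\subsection{Extension beyond a convex boundary}

\begin{lemma}[Convex extension]\label{lm:ext}
Let $W$ be positive, with a convex boundary component $\Sigma$. Let $\hat g$ be a metric, and $\rho,\hat\psi$ be functions, near $\Sigma\times\{0\}$ in $\Sigma\times\R$. Suppose that along $\Sigma\times\{0\}$ we have $\rho=0$, $\Hess_{\hat g}\rho>0$, and $\rho$ has positive derivative in the $\R$-direction.

Then there is $A>0$ with the following property. For every large $C$, the structure of $W$ extends positively over an external collar, and agrees near the new boundary with $(A^2\hat g,\ \hat\psi+C\rho+\mathrm{const})$ on $\{\rho\le0\}$.
\end{lemma}

\begin{proof}
In Gaussian coordinates write $\hat g=dr^2+\hat g_r$ for $r\in[-\delta,0]$. For small $\delta$ we have $\del_r\hat g_r>0$, $\del_r\rho>0$ and $\Hess\rho>0$ there. Extend $g$ beyond $\Sigma$ as $dt^2+g_t$, $t\in[0,\delta]$, with $\del_tg_t>0$.

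Choose $A$ with $A^2\hat g_{-\delta}>g_\delta$. Join these two metrics linearly, and smooth the two corners of the resulting path. We obtain a collar $dt^2+g_t$, $t\in[0,T]$, with $\del_tg_t>0$, whose last portion carries $A^2\hat g$.

Let $\chi(t)$ be smooth and vanish for $t\le0$, with $\chi',\chi''>0$ for $t>0$. Then
\[
\Hess\chi=\chi''\,dt^2+\tfrac12\chi'\,\del_tg_t>0\qquad(t>0).
\]
Take $c>0$ so small that $\rho+c<0$ near $r=-\delta$, including the region of smoothing. Take $\kappa>0$ with $\kappa\chi(T)<c$. A regularized maximum of $\kappa\chi$ and $\rho+c$ on the last portion, extended by $\kappa\chi$, is a smooth function $\rho_1$. It vanishes on $W$, has positive Hessian for $t>0$, and equals $\rho+c$ near $t=T$.

Let $\psi_0$ be any extension of $\psi$ which equals $\hat\psi$ near $t=T$. We have $\Ric+\Hess\psi_0>0$ on a neighborhood of $W$, and $\Hess\rho_1$ is uniformly positive outside this neighborhood. Hence $\psi_0+C\rho_1$ is as required for all large $C$.
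\end{proof}

\begin{corollary}[From convex to cylindrical]\label{cr:out}
A convex boundary component $\Sigma$ of a positive manifold can be turned, by adding a collar, into an outlet with any prescribed positive cross-section $(g_\Sigma,\psi_\Sigma)$.
\end{corollary}

\begin{proof}
Choose $h$ on $[-1,1]$ with $b(0)>0$, $b'\le0$, and $b=0$ near $1$. Apply Lemma~\ref{lm:ext} to $\hat g=dt^2+h^2g_\Sigma$, $\rho=\e^t-1$ and $\hat\psi=\psi_\Sigma$, and continue the same structure over $[0,1]\times\Sigma$. There $\mu=C\e^t-mb$. For large $C$, the last term of \eqref{eq:warp} is nonnegative and the coefficient of $v_0^2$ is arbitrarily large. The mixed term does not depend on $C$. Since $\Ric^\Sigma_\infty>0$, positivity follows.
\end{proof}

\subsection{Attaching handles}

\begin{proposition}[Generalized handles]\label{pr:handle}
Let $W$ be a positive $n$-manifold with a convex boundary component $\Sigma$. Let $Y$ be a block of dimension $k$, $3\le k\le n$, with a round inlet $\Sph^{k-1}$. Attach $Y\times D^{n-k}$ to $W$ by any embedding $\Sph^{k-1}\times D^{n-k}\to\Sigma$. Then the result has a positive structure, unchanged on $W$, for which the new boundary components are convex.
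\end{proposition}

\begin{proof}
It suffices to achieve weak convexity. If $k=n$, apply Corollary~\ref{cr:out} and Lemma~\ref{lm:neck}. Assume $k<n$, and put $m:=k-1$.

\emph{Step 1: a model.} On $[-1,4]\times\Sph^m\times\R^{n-k}$, with first and last coordinates $t$ and $y$, consider
\[
g_0=dt^2+h(t)^2g_{\Sph^m}+|dy|^2,\qquad\rho=\chi(t)+|y|^2-1.
\]
Here $b=h'/h$ is nonincreasing, positive for $t<3$, and zero for $t\ge3$. The function $\chi$ is as in the proof of Lemma~\ref{lm:ext}, with $\chi(1)=1$. We have
\[
\Hess_{g_0}\rho=\chi''dt^2+\chi'bh^2g_{\Sph^m}+2|dy|^2\ge0.
\]
On the compact set $Q:=\{\rho\ge0,\ |y|\le1,\ t\le2\}$, a null vector $v\ne0$ of this form can occur only where $t\le0$ and $|y|=1$, and it satisfies $dy(v)=0$.

Let $\beta(t)\ge0$ equal $1$ for $t\le1$ and $0$ for $t\ge2$. Put $u:=\beta(t)|y|^2$ and $\hat g:=\e^{2\kappa u}g_0$. Then
\[
\Hess_{\hat g}\rho(v,v)=\Hess_{g_0}\rho(v,v)
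+\kappa\big(\langle\nabla u,\nabla\rho\rangle|v|^2-2\,du(v)\,d\rho(v)\big),
\]
with products and gradients taken in $g_0$. On the null vectors just described the coefficient of $\kappa$ equals $4|v|^2$. By compactness, we can fix $\kappa>0$ such that $\Hess_{\hat g}\rho>0$ on $Q$. The hypersurface $\{|y|=1\}$ is weakly convex for $g_0$. It remains so for $\hat g$, because $\del_\nu u\ge0$.

\emph{Step 2: connecting the model to $W$.} The regular level set $\Sigma_0:=\{\rho=0\}$ is a product of $\Sph^m$ and an $(n-k)$-disc. Identify it with the attaching region in $\Sigma$, radially in $y$.

We extend $\hat g$ and $\rho$ from a neighborhood of $\Sigma_0\cap\{t\ge-1/3\}$ to data along all of $\Sigma$ as in Lemma~\ref{lm:ext}. In Gaussian coordinates $\hat g=dr^2+\hat g_r$, use a partition of unity on $\Sigma$ to patch $\hat g_r$ with any family of metrics having positive $r$-derivative, and to patch $\rho$ with $r$. Do this without changing the data over $\Sigma_0\cap\{t\ge-2/3\}$. The tangential part of $\Hess\rho$ is then positive along $\Sigma$. Add to $\rho$ a large multiple of $\zeta r^2$, where $\zeta\ge0$ vanishes on $\Sigma_0\cap\{t\ge-1/3\}$ and equals $1$ outside $\Sigma_0\cap\{t>-2/3\}$. This makes the full Hessian positive along $\Sigma$.

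Apply Lemma~\ref{lm:ext} with $\hat\psi=0$, and adjoin the region $\{\rho\ge0,\ |y|\le1,\ t\ge0\}$ of the model, with the structure $(A^2\hat g,\ C\rho+\mathrm{const})$. Near $\Sigma_0\cap\{t\ge0\}$ the union is simply $\{|y|\le1\}$, so it is smooth. Its boundary consists of a part of the convex hypersurface $\{\rho=0\}$, continued smoothly by $\{|y|=1\}$, and of the face $\{t=4\}$.

For large $C$ the structure is positive on $Q$. On $\{t\ge2\}$ it is, up to scale, the product of the two weighted manifolds
\[
\big([2,4]\times\Sph^m,\ dt^2+h^2g_{\Sph^m},\ C\chi\big),\qquad
\big(D^{n-k},\ |dy|^2,\ C|y|^2\big).
\]
The second is positive. So is the first for large $C$, by \eqref{eq:warp}, because $m\ge2$, $b\ge0$ and $b'\le0$.

\emph{Step 3: inserting $Y$.} The first factor has a round outlet at $t=4$. Join $Y$ to it by Lemma~\ref{lm:neck}, and take the product with the second factor. This attaches $Y\times D^{n-k}$ positively, and the lateral boundary $\{|y|=1\}$ is weakly convex.

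It remains to round the corner at each outlet of $Y$. Let $t'\in[-\delta,0]$ be the cylindrical coordinate there. Retain only $\{\chi_1(t')+|y|^2\le1\}$, where $\chi_1$ is smooth and convex, vanishes near $-\delta$, and has $\chi_1(0)>1$. This is a regular sublevel set of a convex function, so its boundary is smooth and weakly convex.
\end{proof}

\begin{proposition}[Simply connected cobordisms]\label{pr:cob}
Let $V$ be a compact simply connected manifold of dimension $n\ge5$. Let $\Sigma$ be a simply connected component of $\del V$, with a positive structure $(g_\Sigma,\psi_\Sigma)$. Then $V$ has a positive structure for which $\Sigma$ is an inlet with this cross-section and the other boundary components are convex.
\end{proposition}

\begin{proof}
By \cite[Theorem~8.1]{Mi2}, $V$ is obtained from $[0,1]\times\Sigma$ by attaching handles of index at least $2$, in order of increasing index. The product metric and the weight $\psi_\Sigma+\e^t$ make $[0,1]\times\Sigma$ positive, with an inlet at $t=0$. We make the other component convex. Handles of index $k\ge3$ are covered by Proposition~\ref{pr:handle}, with $Y=D^k$ from Lemma~\ref{lm:round}(ii).

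Consider a $2$-handle, attached to the manifold $W$ built so far. The boundary component receiving it is simply connected and has dimension at least $4$, so the attaching circle is isotopic to a standard one. The attachment is therefore a boundary connected sum with one of the two linear $D^{n-2}$-bundles over $\Sph^2$.

Let $N$ be $\mathbb{CP}^2$ or $\Sph^2\times\Sph^2$, and let $Y$ be the block of Lemma~\ref{lm:core}. Attach $Y\times D^{n-4}$ along a standard $\Sph^3\times D^{n-4}$ in a disc of the boundary. The result is the boundary connected sum of $W$ with $(N\setminus\Int D^4)\times D^{n-4}$. For $N=\mathbb{CP}^2$ this summand is the nontrivial bundle. For $N=\Sph^2\times\Sph^2$ it is the boundary connected sum of two trivial bundles, and we cancel one of them by a $3$-handle. Thus Proposition~\ref{pr:handle} covers both kinds of $2$-handle.
\end{proof}

\section{Finiteness of fundamental groups}\label{sc:pi}

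Throughout this section $(M,g,\psi)$ is complete and satisfies \eqref{eq:main}.

\subsection{Large balls}

\begin{theorem}[Large balls carry the fundamental group]\label{th:ball}
For every $p\in M$ and all sufficiently large $R$, the inclusion of the open ball $B_R:=B(p,R)$ induces an isomorphism $\pi_1(B_R)\to\pi_1(M)$ of finite groups.
\end{theorem}

\begin{proof}
Call a loop at $p$ \emph{short} if its length is at most the constant $l_0$ of Lemma~\ref{lm:loop}. Let $R>l_0$.

We claim that a loop at $p$ of length less than $2R$ is homotopic in $B_R$ to a short loop. Consider the finite-dimensional manifold of broken geodesic loops $\gamma$ with $\int_0^1|\dot\gamma|^2<4R^2$, as in \cite[\S16]{Mi1}. All these loops lie in $B_R$. The smaller closed sublevel sets of the energy are compact, so the energy attains its minimum on each component. A minimizer is a geodesic of index zero, and hence is short. This proves the claim.

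The group $\pi_1(B_R)$ is generated by loops of length less than $2R$: subdivide a loop finely and join the division points to $p$ by minimal geodesics. By the claim it is generated by short loops, and a product of two short loops is again homotopic to a short loop. So every element of $\pi_1(B_R)$, and thus of $\pi_1(M)$, is represented by a short loop. This gives surjectivity.

By the Arzel\`a--Ascoli theorem, short loops fall into finitely many homotopy classes in $B_{l_0}$. This gives finiteness. For large $R$, those of the classes which are trivial in $M$ are already trivial in $B_R$, which gives injectivity.
\end{proof}

\subsection{Complements of compact domains}

\begin{theorem}[Finite presentation at infinity]\label{th:fp}
For every compact domain $W\subset M$ and every component $E$ of $M\setminus\Int W$, the group $\pi_1(E)$ is finitely presented.
\end{theorem}

\begin{proof}
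By Theorem~\ref{th:ball} we may assume $W\ne\emptyset$. Let $\wt E$ be the universal cover of $E$, with its length distance $d$, and call $r:=d(\cdot,\del\wt E)$ the \emph{height}. The group $G:=\pi_1(E)$ acts freely and properly by isometries, and cocompactly on each sublevel set of $r$. As $\del E$ is compact, Lemma~\ref{lm:Lap} applies to $\wt E$ with some $c_0\ge0$. Set
\[
\lambda:=4\sqrt H,\qquad D:=10\lambda,\qquad R:=10(D+c_0).
\]
We will construct a map $\Pi:\wt E\to\{r\le R\}$, not necessarily continuous, which is the identity on $\{r\le R\}$ and satisfies
\begin{equation}\label{eq:coarse}
\sup\big\{d(\Pi(x),\Pi(y))\,\big|\,d(x,y)\le D\big\}<\infty.
\end{equation}

\emph{Step 1: diffusions.} For $r(x)>1$, let $X^x$ be the diffusion generated by $L$, started at $x$ and stopped on reaching height $1$. Recall that if $u,\phi$ are locally Lipschitz and $Lu\le\phi$ in the barrier sense, then $u(X_t)-\int_0^t\phi(X_s)\,ds$ is a local supermartingale. (By the maximum principle, $u$ differs locally from a solution of $Lv=\phi$ by a superharmonic function.) Thus \eqref{eq:Lr} gives
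\begin{equation}\label{eq:Er}
\E\big[\e^{T}r(X^x_T)\big]\le r(x)+c_0\e^t
\end{equation}
for every stopping time $T\le t$ not exceeding the hitting time of height $1$. In particular, the projection of $X^x$ to $E$ does not leave all compact sets in finite time, so $X^x$ does not explode.

Likewise, let $X,Y$ be independent diffusions from $x,y$. By \eqref{eq:Ld},
\begin{equation}\label{eq:Ed}
\E\big[\e^{2T}d(X_T,Y_T)^2\big]\le d(x,y)^2+\tfrac12H\e^{2t}
\end{equation}
for every stopping time $T\le t$ up to which both heights exceed $1$ and $d(X,Y)<r(X)$.

\emph{Step 2: guides.} Let $r(x)>R$, and let $X,Y$ be independent diffusions from $x$. Let $T_0$ be the minimum of $1$ and the time when $X$ reaches height $R$. Apply \eqref{eq:Ed} to the minimum of $T_0$ and the time when $d(X,Y)$ reaches $\lambda$. It shows that $d(X,Y)$ reaches $\lambda$ during $[0,T_0]$ with probability at most $H\e^2/(2\lambda^2)<1/4$.

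By Fubini's theorem we can select a sample path of $X$, denoted by $\gamma_x:[0,t_x]\to\{r\ge R\}$, with the following properties. It is continuous and starts at $x$. We have $t_x\le1$, and either $t_x=1$ or $r(\gamma_x(t_x))=R$. Finally, the event
\[
\mathcal A_x:=\big\{d(X^x_t,\gamma_x(t))<\lambda\text{ for all }t\in[0,t_x]\big\}
\]
has probability at least $3/4$. We call $\gamma_x$ the \emph{guide} of $x$. Put $\Phi(x):=\gamma_x(t_x)$ if $r(x)>R$, and $\Phi(x):=x$ otherwise.

If $t_x=1$, then \eqref{eq:Er} gives $\frac34\e\,(r(\Phi(x))-\lambda)\le r(x)+c_0\e$. Hence
\begin{equation}\label{eq:down}
r(\Phi(x))\le\frac4{3\e}r(x)+\lambda+\frac43c_0\le\frac23r(x).
\end{equation}
Every orbit of $\Phi$ therefore reaches $\{r\le R\}$ after finitely many steps. We define $\Pi(x)$ as its terminal point.

\emph{Step 3: guides stay together.} Let $r(x),r(y)>R$ and $d(x,y)\le D$. Put $\ell(t):=d(\gamma_x(t),\gamma_y(t))$ for $t\le\min\{t_x,t_y\}$. We claim that
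\begin{equation}\label{eq:together}
\ell(t)\le\big(\tfrac14+\sqrt2\,\e^{-t}\big)D.
\end{equation}
The right-hand side is less than $2D$. So, by continuity, we may assume $\ell\le3D$ on $[0,t]$.

Take independent diffusions $X,Y$ from $x,y$. Let $T$ be the minimum of $t$ and the first time when $d(X,Y)\ge R/2$ or $r(X)\le3R/4$. The event $\mathcal A_x\cap\mathcal A_y$ has probability greater than $1/2$. On it we have $T=t$, because $3D+2\lambda<R/2$ and $\lambda<R/4$. Thus \eqref{eq:Ed} yields
\[
\tfrac12\e^{2t}\max\{\ell(t)-2\lambda,0\}^2\le D^2+\tfrac12H\e^{2t}.
\]
Since $2\lambda+\sqrt H\le D/4$, this proves \eqref{eq:together}. In particular, $d(\Phi(x),\Phi(y))\le D$ whenever $t_x=t_y=1$.

\emph{Step 4: guides at bounded height.} We claim that for each $R'$ there is $\Lambda(R')<\infty$ such that
\begin{equation}\label{eq:low}
r(\gamma_x(t))\le R'\quad\Longrightarrow\quad d(\gamma_x(t),\Pi(x))\le\Lambda(R').
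\end{equation}
By \eqref{eq:Er}, there is $R''$ such that a diffusion starting at height at most $R'+\lambda$ stays below $R''$ for unit time with probability at least $3/4$. The region $\{1\le r\le R''\}$ is cocompact, so the local geometry and the drift are uniformly bounded there. Hence there is $\Lambda'$ such that this diffusion stays within $\Lambda'$ of its starting point for unit time with probability at least $1/2$.

Apply this to $X^x$ from time $t$ on, by the Markov property. Since $\mathcal A_x$ has probability greater than $1/2$, some path in $\mathcal A_x$ moves by at most $\Lambda'$ during $[t,t_x]$. Therefore $d(\gamma_x(t),\Phi(x))\le\Lambda'+2\lambda$. The height of $\Phi(x)$ is then bounded in terms of $R'$, and by \eqref{eq:down} so is the number of remaining steps. The same argument, with $t=0$, bounds the displacement in each of them. This proves \eqref{eq:low}.

Now let $d(x,y)\le D$. Replace $(x,y)$ by $(\Phi(x),\Phi(y))$ as long as both heights exceed $R$ and $t_x=t_y=1$. By Step~3 the distance stays at most $D$. The process ends in one of two ways. Either one point has height at most $R$, and the other lies within $D$ of it. Or one guide ends at height $R$, and at that time the other guide lies within $2D$ of it. In both cases \eqref{eq:low} gives $d(\Pi(x),\Pi(y))\le2D+\Lambda(R+2D)$. This proves \eqref{eq:coarse}.

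\emph{Step 5: a presentation.} We conclude as in \cite{Al}. Fix $o\in\{r\le R\}$. Following $\Pi$ by a nearest point map to the orbit $Go$, we get $P:\wt E\to G$ with $P(\alpha o)=\alpha$ for all $\alpha\in G$. By \eqref{eq:coarse}, cocompactness and properness, there is a finite symmetric set $S\subset G$ such that
\[
d(x,y)\le D\quad\Longrightarrow\quad P(x)^{-1}P(y)\in S.
\]
Subdividing a path from $o$ to $\alpha o$ shows that $S$ generates $G$.

For each $s\in S$ choose a path from $o$ to $so$, divided into $q$ arcs of length at most $D$, with $q\ge2$ independent of $s$. A relation in $S$ determines a loop in $\wt E$ made of translates of these paths. Applying $P$ to the division points gives a new word, equal to the original one modulo relations of length at most $q+1$. The loop bounds a disc. Triangulate the disc into triangles whose images have diameter at most $D$, and apply $P$ to the vertices. This expresses the new word as a consequence of relations of length at most $3$. Extra vertices on the boundary are also accounted for by such relations, since each arc has diameter at most $D$. Hence the finitely many relations of length at most $q+1$ present $G$.
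\end{proof}

\section{Topological type}\label{sc:top}

\subsection{Existence theorems}

\begin{theorem}[Failure of the finite type conjecture]\label{th:counter}
For every $n\ge3$, there is a complete simply connected weighted $n$-manifold with $\Ric_\infty>g$ which has a Cantor set of ends. For every $n\ge4$, there is one with a single end and infinite second Betti number. None of them has finite topological type.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{pr:tree}, taking as the root a disc from Lemma~\ref{lm:round}(i). For the first example, let all other blocks be spheres with one inlet and two outlets, from Lemma~\ref{lm:round}(ii). For the second, use an infinite chain of the blocks of Lemma~\ref{lm:core} with $N=\Sph^2\times\Sph^{n-2}$. A manifold of finite topological type has finitely many ends and finite Betti numbers.
\end{proof}

\begin{theorem}[Existence in high dimensions]\label{th:exist}
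Let $M$ be a simply connected open manifold of dimension $n\ge6$, exhausted by compact domains whose boundary components are simply connected. Then $M$ carries a complete metric and a weight with $\Ric_\infty>g$. This applies in particular if $M$ has finitely many ends, each simply connected at infinity.
\end{theorem}

\begin{proof}
We may assume that each domain lies in the interior of the next. Cut $M$ along all their boundary components, and also along the boundary of a small ball disjoint from them. By van Kampen's theorem, $\pi_1(M)$ is the free product of the fundamental groups of the pieces and of the dual graph. So the pieces are simply connected and the graph is a tree. Take the ball as the root. It is a block with a round outlet, by Lemma~\ref{lm:round}(i).

Each of the other cutting hypersurfaces $\Sigma$ is closed, simply connected and of dimension at least $5$. We fix a positive structure on it as follows. By Proposition~\ref{pr:cob}, the complement of an open ball in $\Sigma$ is positive with a round inlet. By Lemma~\ref{lm:neck} it can be joined to a disc with a round outlet.

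Apply Proposition~\ref{pr:cob} to each piece other than the root, with the inlet facing the root. By Corollary~\ref{cr:out}, turn the remaining boundary components into outlets with the chosen cross-sections. Proposition~\ref{pr:tree} now proves the first assertion.

For the second, recall that in dimensions at least $5$ an isolated end which is simply connected at infinity has arbitrarily small neighborhoods with compact simply connected boundary \cite[Theorem~3.10]{Si}.
\end{proof}

\begin{corollary}[Homotopy types]\label{cr:homotopy}
Every simply connected, countable, finite-dimensional CW complex is homotopy equivalent to a complete one-ended weighted manifold satisfying \eqref{eq:main}.
\end{corollary}

\begin{proof}
Such a complex is homotopy equivalent to a locally finite polyhedron of finite dimension, and hence to an open set $U\subset\R^k$ with $k\ge3$. Put $M:=U\times\R^3$, and let $K\subset U$ be compact. A point or a loop in $M\setminus(K\times D^3)$ can be moved off $U\times\{0\}$, and then radially into the simply connected set $U\times(\R^3\setminus D^3)$. So $M$ has one end, which is simply connected at infinity, and Theorem~\ref{th:exist} applies.
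\end{proof}

\begin{remark}[Sharpness]\label{rm:sharp}
(a) Some hypothesis at infinity is needed in Theorem~\ref{th:exist}. The Whitehead manifold contains a compact domain whose complement has infinitely generated fundamental group (see \cite{Tu}). By Theorem~\ref{th:fp}, its product with $\Sph^k$, $k\ge2$, carries no complete structure satisfying \eqref{eq:main}, although it is simply connected.

(b) Every finitely presented group $G$ occurs in Theorem~\ref{th:fp}, in each dimension $n\ge6$. Let $V\subset\Sph^n$ be the complement of an open regular neighborhood of a finite $2$-complex with fundamental group $G$. Then $V$ is simply connected and $\pi_1(\del V)=G$. Applying Proposition~\ref{pr:cob} to $V$ minus a ball, and filling in the ball, we make $V$ positive with convex boundary. Shrink it until $\Ric_\infty>g$. Extend the metric over $[0,\infty)\times\del V$ as $dt^2+g_t$ with $\del_tg_t>0$, and extend the weight arbitrarily. Adding a function of $t$ with sufficiently large first and second derivatives, as in Lemma~\ref{lm:ext}, gives \eqref{eq:main}.
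\end{remark}

\subsection{Classification in dimension three}

\begin{theorem}[Three-manifolds]\label{th:3d}
An orientable open $3$-manifold $M$ carries a complete metric and a weight satisfying \eqref{eq:main} if and only if it is diffeomorphic to
\[
N\setminus\bigcap_{i\ge1}Z_i,
\]
where $N$ is a spherical space form, each $Z_i\subset N$ is a nonempty finite union of disjoint smooth closed balls, and $Z_{i+1}\subset\Int Z_i$.
\end{theorem}

\begin{proof}
We will use that every diffeomorphism of $\Sph^2$ is isotopic to an isometry \cite{Sm}. Given $N$ and $(Z_i)$, cut $N\setminus\bigcap Z_i$ along the spheres in all the $\del Z_i$. The root $N\setminus\Int Z_1$ is a block by Lemma~\ref{lm:round}(i), and the other pieces are blocks by Lemma~\ref{lm:round}(ii). Proposition~\ref{pr:tree} gives the required structure.

Conversely, assume \eqref{eq:main} and fix $p\in M$. By \cite{Ri}, almost every $R$ is a regular value of $d(p,\cdot)$, in the sense of the critical point theory of distance functions. For such $R$, smoothing the distance function and following a gradient-like field gives a compact domain $W$, with $B_{R-1}\subset W\subset B_R$, which is a deformation retract of $B_R$. By Theorem~\ref{th:ball}, $M$ is therefore exhausted by connected compact domains $W_i\subset\Int W_{i+1}$ for which $\pi_1(W_i)\to\pi_1(M)$ is an isomorphism of finite groups.

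Poincar\'e--Lefschetz duality gives $b_1(\del W_i)\le2b_1(W_i)=0$, so $\del W_i$ consists of spheres. The map $\pi_1(W_i)\to\pi_1(W_{i+1})$ is onto. Hence, by van Kampen's theorem, each component of $W_{i+1}\setminus\Int W_i$ is simply connected and meets $W_i$ in a single sphere.

By Perelman's theorem, a closed $3$-manifold with finite fundamental group is a spherical space form (see \cite{MT}). Thus $W_1$ is a space form $N$ with finitely many open balls removed, and each of the components above is $\Sph^3$ with finitely many open balls removed. We can therefore extend the embedding $W_1\subset N$ successively to all the $W_i$, placing each new component in the complementary ball to whose boundary it is attached. The sets $Z_i:=N\setminus\Int W_i$ are as required.
\end{proof}

\begin{remark}[What is not decided]
In dimensions $n\ge4$ our necessary and sufficient conditions do not coincide, and we do not obtain a full classification. The examples above are not solitons, and we make no claim about finite topological type when equality holds in \eqref{eq:main}.
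\end{remark}

\end{document}
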